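\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\Oc{\mathcal O}
\newcommand\Lc{\mathcal L}
\newcommand\Ac{\mathcal A}
\newcommand\Rc{\mathcal R}
\newcommand\Tc{\mathcal T}
\newcommand\Gf{\mathfrak G}
\newcommand\GL{\mathrm{GL}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\ord{\mathrm{ord}}
\newcommand\gr{\mathrm{gr}}
\newcommand\FM{\mathrm{FM}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[$\Lc$-invariants of symmetric powers]{Non-vanishing of $\Lc$-invariants of symmetric powers of non-ordinary modular Galois representations}
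\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq5$ be a prime, $C$ a non-ordinary irreducible component of the eigencurve and $\rho$ its Galois representation. We prove, for every $n\geq1$, that the Greenberg--Benois $\Lc$-invariant of $\Sym^{2n}\rho\otimes\det^{-n}\rho$, twisted by any Artin representation of critical parity, is not identically zero on $C$. No assumption is made on the level or on the residual representation. It follows that the non-vanishing conjecture holds for all but finitely many eigenforms of given level and bounded positive slope. For these forms, the trivial zero of the characteristic power series of the cyclotomic Selmer module has exactly the expected order. The main step is to show that $C$ contains infinitely many Steinberg points with non-zero Fontaine--Mazur invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

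The subject of this paper is the non-vanishing of the $\Lc$-invariants of even symmetric powers of modular Galois representations.

We begin with the origin of the question. At a trivial zero, the leading term of a $p$-adic $L$-function should be the product of a classical $L$-value and of a constant, the $\Lc$-invariant. R.~Greenberg \cite{Gr} defined this constant for ordinary representations by means of Galois cohomology, and conjectured that it never vanishes. D.~Benois \cite{Be1} extended the definition to the non-ordinary case.

For a two-dimensional representation $\rho$, put $\Ac^n(\rho)=\Sym^{2n}\rho\otimes\det^{-n}\rho$. When $\rho$ comes from an eigenform of finite slope, these representations are the basic examples of trivial zeros. For Tate curves the invariant is computed locally (see \cite{Gr}, \cite{Hi2}), but at a prime of good reduction it is a global quantity. For $n=1$ it is, up to a constant, the logarithmic derivative of the $U_p$-eigenvalue $a_p$ with respect to the weight (see \cite{Hi1}, \cite{Mok}). Since $a_p$ is not constant, it is non-zero for almost all members of a family.

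For $n>1$, R.~Harron and A.~Jorza \cite{HJ} gave a formula in terms of derivatives of Hecke eigenvalues on a larger group. These derivatives are taken in directions transverse to the locus of symmetric powers, so the previous argument gives nothing. X.~Zhang \cite{Zh} related these invariants, for a Hida family, to the characteristic power series of cyclotomic Selmer groups. His results are conditional on the following statement.

\begin{conjecture}[\cite{Zh}]\label{conj}
The $\Lc$-invariant of $\Ac^n$ of a non-CM Hida family is not identically zero.
\end{conjecture}

We prove the corresponding statement for every family of positive slope. Let $\sigma$ be an Artin representation of $G_\Q$ on which complex conjugation acts by $(-1)^{n+1}$. This is the condition under which $\Ac^n(\rho)\otimes\sigma$ is critical, so a twist is necessary when $n$ is even. The expected order of the trivial zero is
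\[
e=\dim\sigma^{G_{\Q_p}} .
\]

\begin{theorem}\label{A}
Let $p\geq5$, let $C$ be a non-ordinary irreducible component of the eigencurve, and let $\rho$ be its Galois representation. Let $n\geq1$ and let $\sigma$ be as above, with $e\geq1$. Then the $\Lc$-invariant of $\Ac^n(\rho_x)\otimes\sigma$ is defined for all $x$ outside a discrete subset of $C$, and it is a non-constant meromorphic function of $x\in C$.
\end{theorem}

For individual forms this gives the following.

\begin{theorem}\label{B}
Fix $p\geq5$, $n$ and $\sigma$ as in Theorem \ref{A}, a level $Np^j$ and a real number $h$. For all but finitely many normalized cuspidal eigenforms $f$ on $\Gamma_1(Np^j)$, of any weight, with $0<v(a_p(f))\leq h$, the representation $W=\Ac^n(\rho_f)\otimes\sigma$ has the following properties.
\begin{enumerate}
\item Its $\Lc$-invariant is defined and non-zero.
\item Its Selmer module over the cyclotomic $\Z_p$-extension is torsion, and the characteristic power series vanishes at $S=0$ to order exactly $e$.
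\end{enumerate}
\end{theorem}

The definitions are recalled in Section 5. For odd $n$ one may take $\sigma=1$. One may also take $\sigma=\mathrm{Ind}_L^\Q1$ for any totally real field $L$, and then $e$ is the number of primes of $L$ above $p$.

Both theorems are deduced from a result on the global geometry of the eigencurve. By a \emph{Steinberg point} we mean a $p$-new cusp form on $\Gamma_1(N)\cap\Gamma_0(p)$. We write $\Lc_\FM$ for its Fontaine--Mazur invariant.

\begin{theorem}\label{C}
Let $p\geq5$. Every non-ordinary irreducible component of the eigencurve contains Steinberg points of arbitrarily large weight $k$ with $v(\Lc_\FM)\leq-k/7$.
\end{theorem}

At such a point, the theorem of J.~Newton and J.~Thorne \cite{NT} on adjoint Selmer groups makes the global invariant equal to $\Lc_\FM^e$, as in Greenberg's computation for Tate curves. Analytic continuation along $C$ then gives Theorem \ref{A}.

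The work closest to Theorem \ref{C} is the proof by R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao \cite{LTXZ} of the ghost conjecture of J.~Bergdall and R.~Pollack \cite{BP}. They describe the Newton polygons of the irreducible components when $p\geq11$ and the residual representation is reducible and very generic at $p$. See \cite{Wa} for the non-generic case, and \cite{An} for the slopes of Fontaine--Mazur invariants in this setting. We do not use these theorems, but we borrow the ghost multiplicities from \cite{BP}. From \cite{LTXZ} we take the idea of bounding the minors of $U_p$ through their coranks and through a comparison of the power and Mahler bases. We also use the estimates of R.~Liu, D.~Wan and L.~Xiao \cite{LWX}.

Our method is to allow a logarithmic error in the ghost estimate, which removes the residual hypotheses. A Harnack inequality on the tree of integral weights shows that the weaker estimate still suffices to follow a single component from the boundary of weight space to a Steinberg point.

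The method needs unbounded slopes on $C$. It does not settle Conjecture \ref{conj} itself, apart from the case in Remark \ref{ordinary}.

In Section 2 we place $C$ in the spectral curve of a free module. In Section 3 we estimate the Fredholm series of this module. In Section 4 we construct the Steinberg points. In Section 5 we study the Selmer complexes and prove the three theorems.

\medskip
\paragraph*{\textbf{Notations}}
Throughout, $p\geq5$ and $N$ is prime to $p$. The valuation $v$ on $\mathbb C_p$ satisfies $v(p)=1$. The field $E/\Q_p$ is finite and sufficiently large, $\Oc$ is its ring of integers and $\Lambda=\Oc[[w]]$.

We denote by $C$ the normalization of a geometrically irreducible component of the eigencurve of tame level $N$ (see \cite{CM}). Unless stated otherwise $C$ is non-ordinary, so that it is cuspidal and $v(a_p)>0$ on $C$. Its tame character $\varepsilon$ is constant, and we put $a=a_p/\sqrt{\varepsilon(p)}$.

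The curve $C$ lies over one disc of weight space. This disc consists of the characters $\chi_w$ of $\Z_p^\times$ with $\chi_w(1+p)=1+w$ and $\chi_w(\zeta)=\zeta^b$ for $\zeta\in\mu_{p-1}$, where $b$ is fixed. We normalize it so that forms of weight $k=m+2$ on $\Gamma_1(N)\cap\Gamma_0(p)$ have character $z^m$ and coordinate $w_m=(1+p)^m-1$. Except in the proof of Lemma \ref{boundary}, $m$ denotes an integer $\geq0$ congruent to $b$ modulo $p-1$. Note that $v(w_m-w_{m'})=1+v(m-m')$.

\section{Fredholm series of free modules}

Put $G=\GL_2(\Q_p)/p^\Z$, $K=\GL_2(\Z_p)$ and $\Pi=\mat01p0$. Let $I\subset K$ be the subgroup of matrices which are upper triangular modulo $p$. The action on the Bruhat--Tits tree shows that $G$ is the amalgam of $K$ and $\langle I,\Pi\rangle$ along $I$. By a \emph{$G$-module} we mean a finitely generated right $\Oc[[K]]$-module with a continuous action of $G$ extending that of $K$.

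\begin{definition}
A $G$-module $M$ is \textbf{free of rank $\nu$} if it is free of rank $\nu$ over $\Oc[[K]]$ and has an $\Oc[[I]]$-basis $\mathbf e_1,\dots,\mathbf e_r$, with $r=(p+1)\nu$, such that $\mathbf e_i\Pi=\mathbf e_{i^*}$ for an involution $i\mapsto i^*$ without fixed points.
\end{definition}

The next lemma is a simple form of a construction of V.~Pa\v{s}k\=unas \cite{Pa}.

\begin{lemma}\label{quotient}
Every $G$-module $H$ is a quotient of a free one.
\end{lemma}

\begin{proof}
Choose a $K$-equivariant surjection $\pi\colon M_0\to H$ with $M_0$ finite free over $\Oc[[K]]$. Let $M_0'$ be a copy of $M_0$, and extend $\pi$ by zero to $M=M_0\oplus M_0'$. Let $(f_i)$ and $(f_i')$ be $\Oc[[I]]$-bases of the two summands. Choose $g_i\in M_0$ with $\pi(g_i)=\pi(f_i)\Pi$. The elements $f_i$ and $f_i'+g_i$ form a basis of $M$. We let $\Pi$ act semilinearly by exchanging $f_i$ and $f_i'+g_i$. This defines an action of the amalgam $G$, for which $\pi$ is equivariant.
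\end{proof}

Fix a free module $M$. A non-singular matrix $\gamma=\mat\alpha\beta cd\in M_2(\Z_p)$ with $p\mid c$ and $p\nmid d$ acts on the continuous functions $\Z_p\to\Lambda$ by
\[
(f|\gamma)(z)=\chi_w(cz+d)\,f\Big(\frac{\alpha z+\beta}{cz+d}\Big).
\]
On $\mathrm{Hom}_I(M,\mathcal C(\Z_p,\Lambda))=\mathcal C(\Z_p,\Lambda)^r$ we have the operator
\[
(U\varphi)(\mathbf e)=\sum_{j=0}^{p-1}\varphi(\mathbf eu_j^{-1})|u_j,\qquad u_j=\mat p0{pj}1 .
\]
Let $\Xi=\{1,\dots,r\}\times\Z_{\geq0}$, and write $\deg\xi=j$ for $\xi=(i,j)$. Let $A$ be the matrix of $U$ in the Mahler basis $\binom zj$, indexed by $\Xi$. Its blocks are integrals of operators $|\gamma u_j$ with $\gamma\in I$, and the upper left entry of $\gamma u_j$ is divisible by $p$. Hence \cite[Proposition 3.14]{LWX} gives
\begin{equation}\label{halo}
A_{\xi,\eta}\in(p,w)^{\max(\deg\xi-\lfloor\deg\eta/p\rfloor,\,0)} .
\end{equation}
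Put $\lambda(j)=j-\lfloor j/p\rfloor$, and $\lambda(J)=\sum_{\xi\in J}\lambda(\deg\xi)$ for a finite set $J\subset\Xi$. The principal minor $\det A_J$ lies in $(p,w)^{\lambda(J)}$. Therefore
\[
F(w,X)=\sum_J(-X)^{\#J}\det A_J
\]
is a Fredholm series over $\Lambda$.

Over the disc $v(w)\geq1$, the operator $U$ is compact on the subspace of functions which are analytic on the closed unit disc. This subspace has the two orthonormal bases $j!\binom zj$ and $z^j$. Rescaling a basis does not change principal minors, so $F=\det(1-XU)$ there. We write $U_J$ for the principal submatrices of $U$ \emph{in the basis $z^j$}.

Let $V_m$ be the space of polynomials over $E$ of degree at most $m$. The group $\GL_2(\Q_p)$ acts on it by the above formula, with the factor $(cz+d)^m$. The linear maps $M\to V_m$ which are equivariant for some open subgroup of $K$ form a smooth representation $\mathcal V_m$, with $(\varphi|g)(\mathbf e)=\varphi(\mathbf eg^{-1})|g$. The central element $p$ acts on it by $p^m$. At $w=w_m$, the basis vectors of degree at most $m$ span the $U$-stable subspace $\mathcal V_m^I$. The operator $\Pi$ sends the vector of index $\xi=(i,j)$ in the power basis to a multiple of the vector of index $\xi^*=(i^*,m-j)$.

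\begin{lemma}\label{mult}
The operator $U+\Pi$ on $\mathcal V_m^I$ has rank at most $\nu(m+1)$. At each of the two points $(w_m,\pm p^{-m/2})$, the two-variable function $F$ has multiplicity at least
\[
\kappa_m=\nu(p-1)(m+1)/2 .
\]
\end{lemma}

\begin{proof}
We have $u_j=\mat011j\Pi$, and the matrices $\mat011j$ together with $1$ represent $I\backslash K$. So $U+\Pi$ factors through $\mathcal V_m^K$, which has dimension $\nu(m+1)$. Each eigenvalue $\pm p^{m/2}$ of $\Pi$ has multiplicity $r(m+1)/2$. Thus $U\mp p^{m/2}$ has a kernel of dimension at least $r(m+1)/2-\nu(m+1)=\kappa_m$ on $\mathcal V_m^I$. The multiplicity of a determinant at a point is at least the corank of the matrix there. Apply this to $\det(1-XU_J)$ for large $J$ and pass to the limit.
\end{proof}

The map $(w,1/a)$ is finite on $C$. Its image is the zero locus $Z(P)$ of an irreducible Fredholm series $P$ over $\Lambda$. Any Fredholm series over $\Lambda$ vanishing on $Z(P)$ is the product of $P$ and another such series (see \cite[\S1.3]{CM}, \cite[\S4]{Con}).

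\begin{proposition}\label{factor}
There is a free module $M$ whose series $F$ factors as $F=PQ$, with $Q$ a Fredholm series over $\Lambda$.
\end{proposition}

\begin{proof}
The first completed homology of the modular curves of tame level $N$ is finitely generated over $\Oc[[K]]$ and has an action of $\GL_2(\Q_p)$. Take its quotient corresponding to the tame character $\varepsilon$, on which $p$ acts by a root of unity. Let $H$ be the sum of the two unramified twists of this quotient on which $p$ acts trivially.

The classical cohomology with coefficients in $V_m$ is recovered from the locally algebraic vectors of completed cohomology (see \cite[\S4]{Em}). So, for every classical cuspidal point $x\in C$ above some $w_m$, the number $a(x)$ is an eigenvalue of $U$ on $\mathrm{Hom}_I(H,V_m)$. Choose $M\to H$ by Lemma \ref{quotient}. Then $F(w,1/a)$ vanishes at all these points, which are Zariski dense in $C$.
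\end{proof}

We keep this $M$ until the end of Section 4. Implied constants, and the constants $c_0,c_1,c_2$, depend only on $p$ and $\nu$.

\section{Some estimates}

For $t>0$, let $x=x_m(t)$ be the Gauss point of the disc $v(w-w_m)\geq t$, so that
\[
v_x\Big(\sum f_i(w-w_m)^i\Big)=\min_i\,(v(f_i)+it).
\]
We call $t$ its \emph{depth}. For $t\leq1$ the point does not depend on $m$ and is written $x(t)$. We put $o=x(1)$. For a Fredholm series $\Phi=\sum\Phi_iX^i$, define
\[
\phi_\Phi(x,h)=\max_i\,(ih-v_x(\Phi_i))=\sum_s\max(h-s,0),
\]
where $s$ runs over the slopes of the Newton polygon of $\Phi$ at $x$, with multiplicity. This is a non-negative convex function of $h$, and $\phi_F=\phi_P+\phi_Q$. Moreover $\phi_\Phi(x_m(t),h)$ is convex in $(t,h)$.

From now on $d$ is a positive multiple of $p$. Put $J_d=\{\xi:\deg\xi<d\}$. Then $\#J_d=rd$ and
\[
\lambda(d)=\frac{p-1}p\,d,\qquad q_d:=\lambda(J_d)=\frac{rd\lambda(d)}2 .
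\]
We often use that, for fixed $\eta>0$ and any $B\geq1$,
\begin{equation}\label{tent}
\sum_{\xi\in\Xi}\max(B-\eta|\deg\xi-d|,0)=O(B^2).
\end{equation}

\subsection{Near the boundary of weight space}

The following lemma is the argument of \cite[\S3]{LWX}, written for our module $M$.

\begin{lemma}\label{boundary}
For $0<t\leq1$ we have $\phi_F(x(t),t\lambda(d))=tq_d$. For real $\theta$ we have
\[
\phi_F\big(x(t),t(\lambda(d)+\theta)\big)=t\big(q_d+rd\theta+O(1+\theta^2)\big).
\]
\end{lemma}

\begin{proof}
We have $v_{x(t)}(\det A_J)\geq t\lambda(J)$ and
\[
\#J\,(\lambda(d)+\theta)-\lambda(J)\leq q_d+rd\theta+\sum_{\xi\in J\triangle J_d}\big(|\theta|-|\lambda(\deg\xi)-\lambda(d)|\big).
\]
This gives the upper bound in both formulas. By convexity in $h$, the first formula then implies the second. The function $\phi_F(x(t),t\lambda(d))-tq_d$ is convex and non-positive on $(0,1]$. So it is enough to show that it vanishes at $t=1/(p-1)$.

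Let $m=d/p-1$. Choose $\psi$ of conductor $p^2$ such that $z^m\psi=\chi_{w_*}$ lies in our disc. Then $v(w_*)=1/(p-1)$. In this weight $U$ is compact on the functions analytic on each coset of $p\Z_p$. These have the orthonormal basis $\lfloor j/p\rfloor!\binom zj$, so the Fredholm series is $F(w_*,X)$. The functions which are polynomial of degree at most $m$ on each coset give a stable subspace $\mathbf S$ of dimension $rd$. The bound on the minors of $A$ yields
\begin{equation}\label{hodge}
v(\det U|_{\mathbf S})\geq q_d/(p-1).
\end{equation}

Let $I'\subset K$ be the subgroup of matrices which are diagonal modulo $p$. Restriction to $p\Z_p$ identifies $\mathbf S$ with the subspace of $\mathcal V_m$ on which $I'$ acts by $\psi^{-1}$ of the lower right entry, and $U$ with $\sum_ju_j$. Let $\omega=\mat0110$. The space $\mathbf S|\omega$ is the analogue of $\mathbf S$ for the character $\psi^{-1}$ and for a twist of $M$ by a character of the determinant which is trivial on $p$. Since \eqref{halo} only uses freeness over $\Oc[[I]]$, the bound \eqref{hodge} also holds for $\mathbf S|\omega$. Now
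\[
u_j\,\omega u_{j'}\omega=p\begin{pmatrix}1-pjj'&pj'\\-pj^2j'&1+pjj'\end{pmatrix}\begin{pmatrix}1&0\\j&1\end{pmatrix},
\]
and $\sum_{j'}\psi^{-1}(1+pjj')=0$ for $j\neq0$. Hence the composite of $U$ and $\omega U\omega$ is $p^{m+1}$ on $\mathbf S$. The valuations of the two determinants therefore have sum $rd(m+1)=2q_d/(p-1)$, and \eqref{hodge} is an equality.

For $t=1/(p-1)$, the Newton polygon at $x(t)$ lies on or below the one at $w_*$. It follows that $\phi_F(x(t),t\lambda(d))\geq t(rd\lambda(d)-q_d)=tq_d$.
\end{proof}

\subsection{Near the integral weights}

Define the excess of a finite set $J$ by
\[
\mathrm{ex}(J)=\sum_{\xi\in J\triangle J_d}|\deg\xi-d|=\sum_{\xi\in J}(\deg\xi-d)-\sum_{\xi\in J_d}(\deg\xi-d).
\]

\begin{lemma}\label{root}
We have $v_o(\det U_J)\geq q_d+(\#J-rd)\lambda(d)+\frac23\mathrm{ex}(J)-O(\log^2d)$.
\end{lemma}

\begin{proof}
Put $\alpha(j)=j-v(j!)$ and $\beta(j)=v(j!)-\lfloor j/p\rfloor$, and extend them to finite sets as we did for $\lambda=\alpha+\beta$. By \eqref{halo}, the $(\xi,\eta)$ entry of $U$ in the basis $j!\binom zj$ has valuation at least $\alpha(\deg\xi)+\beta(\deg\eta)$ at $o$. The change to the basis $z^j$ and its inverse are integral and triangular. By the Cauchy--Binet formula,
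\[
v_o(\det U_J)\geq\min\,(\alpha(J')+\beta(J'')),
\]
where $\#J'=\#J''=\#J$ and the total degree of $J'$ is at least that of $J$. In particular $\mathrm{ex}(J')\geq\mathrm{ex}(J)$.

The function $\beta(j)=v(\lfloor j/p\rfloor!)$ is non-decreasing, so $\beta(J'')\geq\beta(J_d)+(\#J-rd)\beta(d)$. Next, $\alpha(j)-\frac{p-2}{p-1}j$ is always non-negative, and is $O(\log d)$ for $j\leq d$. As $p\geq5$, we get
\[
\alpha(J')-\alpha(J_d)-(\#J-rd)\alpha(d)\geq\sum_{\xi\in J'\triangle J_d}\big(\tfrac34|\deg\xi-d|-O(\log d)\big).
\]
By \eqref{tent}, the right side is at least $\frac23\mathrm{ex}(J')-O(\log^2d)$.
\end{proof}

Put $\epsilon_d(m)=1$ if $m+1\geq2d$, and $\epsilon_d(m)=-1$ otherwise. Put
\[
\mu_d(m)=\min\big(rd,\ r(m+1)-rd\big)-\nu(m+1).
\]
Let $\ell_J(m)$ be the number of $\xi\in J\triangle J_d$ such that $m$ lies in the closed interval with ends $2d-1$ and $2\deg\xi$.

\begin{lemma}\label{corank}
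The order of $\det U_J$ at $w_m$ is at least $\mu_d(m)+\epsilon_d(m)(\#J-rd)-2\ell_J(m)$.
\end{lemma}

\begin{proof}
Let $N_J$ be the number of $\xi\in J$ with $\deg\xi\leq m$ and $\xi^*\notin J$. The corresponding columns of $U_J(w_m)$ do not change if $U$ is replaced by $U+\Pi$. By Lemma \ref{mult}, the corank, and hence the order, is at least $N_J-\nu(m+1)$.

Suppose $m+1\geq2d$. We obtain $N_J$ from $\#J$ by subtracting $1$ for each element of degree $>m$, and $2$ for each pair $\{\xi,\xi^*\}\subset J$. Such an element, or a member of largest degree of such a pair, lies in $J\setminus J_d$ and has $2\deg\xi\geq m$. Thus $N_J\geq\#J-2\ell_J(m)$.

Suppose $m+1<2d$. Then $N_J$ is at least $r(m+1)-\#J$ minus twice the number of pairs disjoint from $J$. A member of smallest degree of such a pair lies in $J_d\setminus J$ and has $2\deg\xi\leq m$. Thus $N_J\geq r(m+1)-\#J-2\ell_J(m)$.
\end{proof}

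Let $\Sigma_d$ be the set of $m$ with $\mu_d(m)>0$, that is, with $(p+1)d/p<m+1<(p+1)d$. Define
\[
s_d(x)=\sum_{m\in\Sigma_d}\epsilon_d(m)\,v_x(w-w_m),\qquad g_d(x)=\sum_{m\in\Sigma_d}\mu_d(m)\,v_x(w-w_m).
\]
The integers $m$ run through a progression of difference $p-1$. On the above interval, the graph of $\mu_d$ is a triangle of height $\nu(p-1)d$ with bounded slopes. Counting terms for $s_d$, and using the trapezoid rule for $g_d$, we find
\begin{equation}\label{numerology}
s_d(o)=\lambda(d)+O(1),\qquad g_d(o)=q_d+O(1).
\end{equation}

\begin{proposition}\label{upper}
Let $x$ be one of the points $x_m(t)$.
\begin{enumerate}
\item If $t\leq1$, then $\phi_F(x,s_d(x))=rd\,s_d(x)-g_d(x)+O(1)$.
\item Let $t\geq1$ and $L\geq\log d$. Assume $v_x(w-w_{m'})\leq L+|m'-2d|/20$ for all $m'\in\Sigma_d$. Then, for $|\theta|\leq L$,
\[
\phi_F(x,s_d(x)+\theta)\leq rd\,(s_d(x)+\theta)-g_d(x)+O(L^2).
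\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma \ref{boundary} and \eqref{numerology}.

For (2), put $\tau_m=v_x(w-w_m)-1\geq0$ and $h=s_d(x)+\theta$. Any analytic function $f$ on $v(w)\geq1$ satisfies $v_x(f)\geq v_o(f)+\sum_{m\in\Sigma_d}\tau_m\ord_{w_m}f$. Lemmas \ref{root} and \ref{corank}, with \eqref{numerology}, give
\begin{multline*}
\#J\cdot h-v_x(\det U_J)-(rd\,h-g_d(x))\\
\leq O(\log^2d)+\sum_{\xi\in J\triangle J_d}\Big(O(L)-\tfrac23|\deg\xi-d|+2\sum_m\tau_m\Big).
\end{multline*}
The inner sum is over the $m\in\Sigma_d$ between $2d-1$ and $2\deg\xi$.

Put $u=|\deg\xi-d|$. These $m$ are consecutive terms of our progression, there are at most $1+(2u+1)/(p-1)$ of them, and $|m-2d|\leq2u+1$. If $m_0$ maximizes $\tau_m$ among them, the others satisfy $\tau_m\leq v(m-m_0)$. Since $v(j!)\leq j/(p-1)$, we obtain
\[
2\sum_m\tau_m\leq2L+\frac{4u+2}{20}+\frac{4u+2}{(p-1)^2}\leq\frac9{20}u+O(L).
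\]
So each $\xi$ contributes at most $O(L)-u/5$, and \eqref{tent} completes the proof.
\end{proof}

\section{Steinberg points and irreducible components}

\subsection{Preliminaries on trees}

Let $T$ be a large number and $R$ the least integer with $p^R\geq5T$. The set $\Sigma$ of $m<(p-1)p^R$ is a system of residues modulo $p^R$, and it contains $\Sigma_d$ for $d\leq3T$. For a set $\mathbf d$ of one or two multiples of $p$ in $[T/2,3T]$, put
\[
L_m=R^4+\tfrac1{20}\min_{d\in\mathbf d}|m-2d|,\qquad\Tc(\mathbf d)=\{x_m(t):m\in\Sigma,\ 0<t\leq L_m\}.
\]
This is a tree, which divides into $p$ branches at every point of depth $1,\dots,R$. Its \emph{core} is the part $1\leq t\leq R+1$. Its \emph{leg} $m$ is $\{x_m(t):R+1\leq t\leq L_m\}$.

A continuous piecewise affine function on the tree is \emph{superharmonic} if, at every point other than the end of a leg, the sum of its right derivatives in $t$ is at most its left derivative. Subharmonic and harmonic functions are defined accordingly.

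For non-zero $f\in\Lambda$, the function $v_x(f)$ is superharmonic. Indeed, its left derivative counts the zeros of $f$ in a closed disc, and its right derivatives count those in disjoint open subdiscs. For $f=w-w_m$ with $m\in\Sigma$ it is harmonic, so $s_d$ and $g_d$ are harmonic. A maximum of subharmonic functions is subharmonic. Hence $\phi_\Phi(x,s(x))$ is subharmonic for every Fredholm series $\Phi$ and every harmonic $s$.

\begin{lemma}\label{harnack}
Let $f\geq0$ be superharmonic on $\Tc(\mathbf d)$, and let $f_m'$ be its right derivative at the beginning of the leg $m$. There is a constant $c_1$ such that, for large $T$:
\begin{enumerate}
\item $R^{-c_1}f(o)\leq f\leq R^{c_1}f(o)$ on the core;
\item $\sum_m\max(f_m',0)\leq R^{c_1}f(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y$ be a point of the core of integral depth. On the adjacent unit segments $f$ is concave and non-negative. So its left derivative at $y$ is at most $f(y)$, and its right derivatives are at least $-f(y)$. By superharmonicity, all of them have absolute value at most $pf(y)$. Hence $f\leq(p+1)f(y)$ on these segments. With $j=\lceil4\log_pR\rceil$, this proves (1) up to depth $j+1$.

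Now let $y$ have depth $j+1$, and let $B$ be the maximum of $f$ on the part of the core beyond $y$. The legs beyond $y$ are indexed by a progression of difference at least $R^4$, so $\sum1/L_m=O(R^{-3})$ over these legs. Concavity and positivity give $f_m'\geq-2B/L_m$.

Consider a derivative of $f$ at a point of the core beyond $y$. It is at least the sum of the $f_m'$ over the legs beyond that point. If we add to it the $f_m'$ of the other legs beyond $y$, the result is at most the left derivative at $y$, hence at most $f(y)$. So this derivative lies between $-O(BR^{-3})$ and $f(y)+O(BR^{-3})$. Integrating over a length at most $R$ gives first $B=O(Rf(y))$, and then $f\geq f(y)/2$ on this part of the core.

(2) We have $\sum_mf_m'\leq f(o)$. The negative terms are bounded using (1), the inequality $f_m'\geq-2f(x_m(R+1))/L_m$, and $\sum_{m\in\Sigma}1/L_m=O(R)$. It remains to enlarge $c_1$.
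\end{proof}

By Proposition \ref{upper} with $L=R^4$, there is a constant $c_0$ such that
\[
\Delta_d(x)=rd\,s_d(x)-g_d(x)-\phi_F(x,s_d(x))+c_0R^8
\]
is non-negative on $\Tc(\{d\})$, and $\Delta_d(o)=O(R^8)$. This function is superharmonic and its derivatives are integers. By Lemma \ref{harnack}(2), it is therefore non-increasing on all but $R^{O(1)}$ legs. Together with Lemma \ref{harnack}(1), this gives the following.

\begin{lemma}\label{good}
There is a constant $c_2>8$ such that, for each $d$, all but $R^{c_2}$ elements $m\in\Sigma$ satisfy $\Delta_d\leq R^{c_2}$ on the whole leg $m$ of $\Tc(\{d\})$. We call such an $m$ \textbf{good for $d$}.
\end{lemma}

\subsection{Existence of Steinberg points}

We regard the weight $k=2+\log(1+w)/\log(1+p)$ as a function on $C$. The ratio $dk/d\log a_p$ is a meromorphic function on $C$.

\begin{theorem}\label{steinberg}
The curve $C$ contains Steinberg points $x$ of arbitrarily large weight $k$ such that
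\[
v\Big(\frac{dk}{d\log a_p}(x)\Big)\geq k/7 .
\]
\end{theorem}

\begin{proof}
The argument has five steps.

\textbf{Step 1}: We show that $P$ is not a polynomial in $X$.

Suppose it has degree $i$. A component of the eigencurve of finite degree over weight space is finite over it (see \cite[Theorem 1.1]{HN}). So the leading coefficient of $P$ has no zero in the open disc. Its valuation is then a constant $\mu$, and $\mu>0$ because $C$ is non-ordinary.

The functions $\phi_P(x(t),t\lambda(d))$ and $\phi_Q(x(t),t\lambda(d))$ are convex and non-negative on $(0,1]$. By Lemma \ref{boundary} their sum is $tq_d$, so both are proportional to $t$. But for large $d$ the first equals $it\lambda(d)-\mu$ on $[1/2,1]$, a contradiction.

Thus $P$ has arbitrarily large slopes at $o$. We choose a large rational number $T$ such that $(1-1/p)T$ is one of them.

\textbf{Step 2}: We choose the weight.

Let $\eta=1/1000$ and fix $d_1\in p\Z\cap[(1-2\eta)T,(1-\eta)T]$. Consider the pairs
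\[
d_2\in p\Z\cap[(1+\eta)T,(1+2\eta)T],\qquad m\in\Sigma\cap[3T,(3+\eta)T],
\]
and put $d_3=p\lfloor m/p\rfloor-d_2$. There are $\gg T^2$ such pairs, and $(d_3,m)$ determines $(d_2,m)$. By Lemma \ref{good}, there are only $O(TR^{c_2})$ pairs for which $m$ fails to be good for one of $d_1,d_2,d_3$. We fix a pair for which $m$ is good for all three.

The integer $m$ belongs to each $\Sigma_{d_i}$, with signs $\epsilon_{d_i}(m)=1,1,-1$. In each of the trees considered, the leg $m$ reaches depth $T/25$. For $j$ consecutive terms $m'$ of $\Sigma$, we have
\[
\sum_{m'\neq m}(1+v(m-m'))=\frac{p}{p-1}\,j+O(R).
\]
In view of \eqref{numerology}, at the point $x_m(t)$ of this leg we get
\[
s_{d_1}=h_1+t,\qquad s_{d_2}=h_2+t,\qquad s_{d_3}=h_3-t,
\]
where the $h_i=d_i+O(R)$ are integers independent of $t$.

\textbf{Step 3}: We follow the chosen slope of $P$ into the leg $m$.

On $\Tc(\{d_1,d_2\})$ put
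\[
\Theta(x)=\phi_P(x,s_{d_1}(x))+\phi_P(x,s_{d_2}(x))-2\phi_P\Big(x,\frac{s_{d_1}(x)+s_{d_2}(x)}2\Big).
\]
This is the sum, over the slopes of $P$ at $x$ lying between $s_{d_1}(x)$ and $s_{d_2}(x)$, of their distances to the nearer of these two numbers. So $\Theta\geq0$, and $\Theta(o)\gg T$ by the choice of $T$.

The function $\phi_P(x,s_d(x))+\Delta_d(x)$ differs from $-\phi_Q(x,s_d(x))$ by a harmonic function. Hence $f=\Theta+\Delta_{d_1}+\Delta_{d_2}$ is non-negative and superharmonic. By Lemma \ref{harnack}, $f\gg TR^{-c_1}$ at the beginning of the leg $m$. By concavity the same holds at $x=x_m(T/50)$. Since $m$ is good for $d_1$ and $d_2$, we conclude that $\Theta(x)>0$.

So $P$ has a slope $h$ at $x$ strictly between $h_1+T/50$ and $h_2+T/50$. Choose $w_*\in\mathbb C_p$ on the circle $v(w-w_m)=T/50$ at which the coefficients of $P$ at both ends of this segment of the Newton polygon have their Gauss valuation. We obtain a zero $(w_*,X_*)$ of $P$ with
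\begin{equation}\label{zero}
v(w_*-w_m)=T/50,\qquad h_1+T/50<-v(X_*)<h_2+T/50 .
\end{equation}

\textbf{Step 4}: We compute two derivatives of $\phi_F$ exactly.

For $R+1\leq t\leq T/25$ we claim that
\begin{align*}
\phi_F(x_m(t),h_2+t)&=\nu(m+1)\,t+\mathrm{const}+O(R^{c_2}),\\
\phi_F(x_m(t),m-h_2-t)&=-p\nu(m+1)\,t+\mathrm{const}+O(R^{c_2}).
\end{align*}
The first formula holds because $m$ is good for $d_2$ and $rd_2-\mu_{d_2}(m)=\nu(m+1)$.

For the second, write $m-h_2-t=s+\theta$ with $s=s_{d_3}(x_m(t))$ and $\theta=O(R)$ constant. Note that $-rd_3-\mu_{d_3}(m)=-p\nu(m+1)$. The upper bound is Proposition \ref{upper}(2). For the lower bound, use
\[
\phi_F(x,s+\theta)\geq2\phi_F(x,s)-\phi_F(x,s-\theta),
\]
the goodness of $m$ for $d_3$, and the same proposition for $-\theta$.

Both left sides are convex in $t$ and have integral derivatives, and $R^{c_2}=o(T)$. Therefore, on $[T/200,T/50]$, their derivatives are exactly $\nu(m+1)$ and $-p\nu(m+1)$.

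\textbf{Step 5}: We move the zero \eqref{zero} to a Steinberg point.

Put $t_0=m/2-h_2$, so that $t_0\geq0.49\,T$. We substitute
\[
X=p^{-m/2}Y,\qquad w=w_m+\ell\,(Y-Y^{-1}),
\]
and regard $F,P,Q$ as analytic functions of $(\ell,Y)$ on the domain
\[
v(\ell)\geq t_0,\qquad|v(Y)|\leq t_0-T/200 .
\]
For a non-zero function $\Phi=\sum_{i\in\Z}\Phi_i(\ell)Y^i$ on this domain, put $n_\Phi(y)=\min_i(v(\Phi_i)+iy)$, where $v(\Phi_i)$ is the Gauss valuation on $v(\ell)\geq t_0$. This is concave in $y$ and additive in products.

For $y\neq0$, the substitution maps the set $\{v(\ell)=t_0,\ v(Y)=y\}$ bijectively onto the set $\{v(w-w_m)=t_0-|y|,\ v(X)=y-m/2\}$. Taking the minimum of $v(F)$ on these sets gives
\[
n_F(y)=-\phi_F\big(x_m(t_0-|y|),\,m/2-y\big).
\]
By Step 4, the derivative of $n_F$ is $p\nu(m+1)$ near the left end of its interval and $\nu(m+1)$ near the right end. Its total drop is thus $2\kappa_m$.

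On the other hand, both $w-w_m$ and $X\mp p^{-m/2}$ are divisible by $Y\mp1$. By Lemma \ref{mult}, $F$ is divisible by $(Y^2-1)^{\kappa_m}$. This factor accounts for the whole drop, so $n_\Phi$ is affine for every divisor $\Phi$ of $F/(Y^2-1)^{\kappa_m}$.

Let $\tilde P$ be the quotient of $P$ by the largest powers of $Y-1$ and $Y+1$ dividing it. It is such a divisor. Hence one term $\tilde P_i(\ell)Y^i$ strictly dominates all the others for $|v(Y)|<t_0-T/200$. By Weierstrass preparation, the number of zeros of $\ell\mapsto\tilde P(\ell,Y)$ in the disc $v(\ell)\geq t_0$ is the same for all $Y$ in this open annulus.

For the zero \eqref{zero} we have
\[
0<t_0-T/50<v(Y_*)<t_0-T/50+h_2-h_1<t_0-T/200,
\]
and $v(\ell_*)=T/50+v(Y_*)>t_0$. So that number is positive. Taking $Y=1$, we find $\ell_0$ with $v(\ell_0)\geq t_0$ and $\tilde P(\ell_0,1)=0$.

Let $P^\circ(w-w_m,Y-1)$ be the homogeneous part of lowest degree of $P$ at $(w,Y)=(w_m,1)$. Then $\tilde P(\ell,1)$ is a non-zero constant multiple of $P^\circ(2\ell,1)$. Hence $P$ vanishes at $(w_m,1)$, and one branch of $Z(P)$ at this point is tangent to the line $w-w_m=2\ell_0(Y-1)$. As $C\to Z(P)$ is finite and surjective, the germ of $C$ at some point $x$ maps onto this branch. At $x$ we have
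\[
v\Big(\frac{dk}{d\log a_p}\Big)=v(\ell_0)-1\geq t_0-1\geq k/7 .
\]

Finally, $x$ has weight $k=m+2>2$ and $a_p^2=\varepsilon(p)p^{k-2}$. Its slope is less than $k-1$, so it is classical by \cite{Col}. The complex absolute value of $a_p$ excludes Eisenstein series and, by Deligne's theorem, $p$-old cusp forms. So $x$ is a Steinberg point.
\end{proof}

\section{Selmer groups and $\Lc$-invariants}

\subsection{Selmer complexes}

Let $\Rc$ be the Robba ring and $\mathbf D$ the functor from $p$-adic representations to $(\varphi,\Gamma)$-modules. The cyclotomic character has Hodge--Tate weight $1$. We identify $H^1(\Rc)$ with $\mathrm{Hom}(\Q_p^\times,E)=E\,\ord\oplus E\log$, where $\log p=0$.

The curve $C$ carries a locally free family $\rho$ of two-dimensional Galois representations. By \cite[\S\S6.3--6.4]{KPX} (see also \cite{Liu}), there is a rank one $(\varphi,\Gamma)$-module $\mathcal F$ over $C$ and a map $\mathcal F\to\mathbf D(\rho)$ which is non-zero on every fibre. At a classical point of weight $k\geq2$ and slope less than $k-1$, its image is saturated. The ratio $\delta$ of the two parameters of this triangulation is given by
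\[
\delta(p)=a^2,\qquad\delta(z)=z\chi_w(z)\quad(z\in\Z_p^\times).
\]

Fix $n$ and $\sigma$ as in the introduction. Put $\sigma_0=\sigma^{G_{\Q_p}}$ and
\[
W=\Ac^n(\rho)\otimes\sigma,\qquad D=\mathbf D(W),\qquad D^-=\Sym^n(\mathbf D(\rho)\otimes\mathcal F^{-1})\otimes\mathbf D(\sigma).
\]
Contracting $n$ times with $\mathcal F$ by the determinant pairing gives a map $D\to D^-$. The $n$-th power of $\mathcal F\to\mathbf D(\rho)$ gives a map $\Rc\otimes\sigma_0\to D^-$. Both maps are defined on the whole of $C$. At a point $x$ where $\mathcal F$ is saturated, $D_x$ has a decreasing filtration $\mathrm{Fil}^i$ with
\[
\gr^i=\Rc(\delta_x^i)\otimes\mathbf D(\sigma)\qquad(-n\leq i\leq n).
\]
There $D_x^-=D_x/\mathrm{Fil}^1$, and $\Rc\otimes\sigma_0$ is a direct summand of $\gr^0$.

Let $\Gf$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$ and the conductor of $\sigma$. The Selmer complex is
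\[
\mathrm{Cone}\big(R\Gamma(\Gf,W)\to R\Gamma(D^-)\big)[-1].
\]
It is perfect, lies in degrees at most $3$, and commutes with base change (see \cite{KPX}, \cite{Po}). We write $\tilde H^i_x$ for the cohomology of its fibre at $x$.

By the parity of $\sigma$, the $(-1)$-eigenspace of complex conjugation on $W$ has rank $(n+1)\dim\sigma$. This is also the rank of $D^-$, so the Euler characteristic of the complex is zero. If $H^0(\Gf,W_x)=0$, then $\tilde H^0_x=0$ and $\sigma_0\subset H^0(D_x^-)$ injects into $\tilde H^1_x$. In that case
\begin{equation}\label{euler}
\dim\tilde H_x^2=\dim\tilde H_x^1+\dim\tilde H_x^3\geq e .
\end{equation}
The classes $\ord$ and $\log$ define two maps
\[
i_\ord,\ i_{\log}\colon\sigma_0\to H^1(\Rc)\otimes\sigma_0\to H^1(D_x^-)\to\tilde H_x^2 .
\]

\begin{definition}\label{defL}
A point $x$ is \textbf{regular} if $H^0(\Gf,W_x)=0$, $\tilde H_x^3=0$ and $i_\ord$ is bijective. For such a point we put $\Lc(W_x)=\det(i_\ord^{-1}\circ i_{\log})$.
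\end{definition}

\begin{remark}\label{compare}
This is the usual invariant. Indeed, let $x$ be regular and classical, of weight $k>2v(a_p)+2$. Then $H^0(\gr^i)=0$ for $i\neq0$. So $H^1(\Rc)\otimes\sigma_0$ injects into $H^1(D_x^-)$, and $H^1_f(D_x^-)=\ord\otimes\sigma_0$. By \eqref{euler} we have $\tilde H_x^1=\sigma_0$, so $H^1(\Gf,W_x)$ also injects into $H^1(D_x^-)$. Since $i_\ord$ is injective, $H^1_f(\Q,W_x)=0$. Moreover, the global classes lying in $H^1(\Rc)\otimes\sigma_0$ are exactly the
\[
\log\otimes\,u-\ord\otimes i_\ord^{-1}i_{\log}(u),\qquad u\in\sigma_0 .
\]
Up to a sign convention, the determinant of the slope of this subspace is the invariant of \cite{Gr} and \cite{Be1} (compare \cite[\S1]{HJ}). These papers assume that $W_x$ is semistable at $p$. Definition \ref{defL} is the same construction without that restriction.
\end{remark}

\subsection{Case of a Steinberg point}

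\begin{lemma}\label{BK}
Let $x$ be a classical non-CM cusp form of weight at least $2$. Then every class of $H^1(\Gf,W_x)$ which is de Rham at $p$ is zero.
\end{lemma}

\begin{proof}
The Weil--Deligne representations of $W_x$ are pure of weight zero at all primes. So $H^1=H^1_f$ at the primes other than $p$, and $H^1_g=H^1_f$ at $p$. It is thus enough to show that $H^1_f(\Q,W_x)=0$.

Complex conjugation is central in the image of $\sigma$, so $\sigma$ becomes trivial over a CM field $L$. The compatible system $\Sym^n\rho_x|_{G_L}$ is regular, irreducible and totally odd polarizable. By \cite[Theorem 5.4.1]{BLGGT}, after enlarging $L$ it comes, up to a twist, from a regular algebraic conjugate self-dual cuspidal representation. The Zariski closure of the image of $G_{L(\mu_{p^\infty})}$ contains $\Sym^n\mathrm{SL}_2$, so this image is enormous in the sense of \cite[\S2]{NT}. Under these conditions, \cite[Theorem A]{NT} states that
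\[
H^1_f(L^+,\mathrm{End}(\Sym^n\rho_x))=0 .
\]
Here complex conjugation acts as minus the adjoint for a symmetric form, hence with trace $-(n+1)$.

Over $L$ this representation is $\bigoplus_{i=0}^n\Ac^i(\rho_x)$. Each summand has two extensions to $G_{L^+}$, on which complex conjugation has trace $1$ and $-1$. So all the extensions which occur have trace $-1$. Now $W_x|_{G_{L^+}}$ is a sum of copies of the extension of $\Ac^n(\rho_x)$ with trace $-1$. We conclude by the injectivity of restriction.
\end{proof}

Let $x$ be a Steinberg point of weight $k$. Then $\delta_x=z^{k-1}|z|$, and $H^2(\Rc(\delta_x))$ is a line. Let $\mathbf c\in H^1(\Rc(\delta_x))$ be the extension class of $\mathbf D(\rho_x)$. Since $\rho_x$ is semistable and not crystalline at $p$, the kernel of
\begin{equation}\label{cup}
\cup\,\mathbf c\colon H^1(\Rc)\to H^2(\Rc(\delta_x))
\end{equation}
is the line spanned by $\log-\Lc_\FM(x)\,\ord$ (see \cite{Cz}, \cite{Be1}). The first part of the next proposition is the formula of \cite{GS} and \cite{Cz}. We include its proof, so that no \'etaleness of the weight map is needed.

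\begin{proposition}\label{value}
Let $x\in C$ be a Steinberg point.
\begin{enumerate}
\item We have $\Lc_\FM(x)=-2\,(d\log a_p/dk)(x)$.
\item The point $x$ is regular and $\Lc(W_x)=\Lc_\FM(x)^e$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $u$ be a local parameter at $x$. Write $\delta\equiv\delta_x(1+u^j\psi)$ modulo $u^{j+1}$, with $\psi\neq0$. Then $\psi=2\alpha\,\ord+\beta\log$, where $\alpha$ and $\beta$ are the coefficients of $u^j$ in $\log a_p$ and in $k$. The quotient of $\Rc(\delta)/u^{j+1}$ by the $\Rc$-span of $u,\dots,u^{j-1}$ is the self-extension of $\Rc(\delta_x)$ defined by $\psi$. The class $\mathbf c$ lifts to it, because the triangulation exists near $x$. Hence $\psi\cup\mathbf c=0$, which gives (1).

(2) The form $x$ has no CM, so $H^0(\Gf,W_x)=0$. The Hodge--Tate weights of $\mathrm{Fil}^1$ are positive, so every class coming from $H^1(\mathrm{Fil}^1)$ is de Rham. By Lemma \ref{BK}, the map $\tilde H_x^1\to H^1(\Gf,W_x)$ is zero.

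From the shape of $\delta_x$, we have $H^0(\gr^i)=0$ for $i\neq0$ and $H^2(\gr^i)=0$ for $i\neq1$. Therefore $\tilde H_x^1=\sigma_0$, $\tilde H_x^3=0$ and
\[
H^2(\mathrm{Fil}^1)=H^2(\Rc(\delta_x))\otimes\sigma_0 .
\]
By \eqref{euler}, $\dim\tilde H_x^2=e$.

Consider the connecting map $\partial\colon H^1(D_x^-)\to H^2(\mathrm{Fil}^1)$. It kills the global classes, so it factors through the image of $H^1(D_x^-)$ in $\tilde H_x^2$. The class of the extension $\mathrm{Fil}^0/\mathrm{Fil}^2$ is a non-zero multiple of $\mathbf c\otimes\mathrm{id}_\sigma$. So on $H^1(\Rc)\otimes\sigma_0$ the map $\partial$ is a non-zero multiple of \eqref{cup} tensored with $\sigma_0$. In particular it is bijective on $\ord\otimes\sigma_0$.

Comparing dimensions, $i_\ord$ is bijective and $\partial$ induces an isomorphism $\tilde H_x^2\simeq H^2(\mathrm{Fil}^1)$. The description of the kernel of \eqref{cup} now gives $i_{\log}=\Lc_\FM(x)\,i_\ord$.
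\end{proof}

Theorem \ref{C} follows from Theorem \ref{steinberg} and Proposition \ref{value}(1).

\subsection{Case of a general point}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\mathcal H$ be the coherent sheaf $H^2$ of the Selmer complex on $C$. The maps $i_\ord$ and $i_{\log}$ come from maps $\sigma_0\otimes\Oc_C\to\mathcal H$. Where $\tilde H_x^3=0$, the fibre of $\mathcal H$ is $\tilde H_x^2$.

Let $Z$ be the set of points where $H^0(\Gf,W_x)\neq0$, or $\tilde H_x^3\neq0$, or $i_\ord$ is not surjective. This is an analytic subset of $C$. By Proposition \ref{value} it contains no Steinberg point. Such points exist by Theorem \ref{C}, and $C$ is irreducible, so $Z$ is discrete.

By \eqref{euler}, every point outside $Z$ is regular, and $i_\ord$ is an isomorphism of sheaves there. So $\Lc(W_x)$ is the ratio of the two sections $\wedge^ei_{\log}$ and $\wedge^ei_\ord$ of the line bundle $\wedge^e(\mathcal H/\text{torsion})$. It is therefore meromorphic on $C$ and holomorphic outside $Z$. At the points of Theorem \ref{C} its valuation is at most $-ek/7$, with $k$ unbounded. Hence it is not constant.
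\end{proof}

Let $\Q_\infty/\Q$ be the cyclotomic $\Z_p$-extension. Let $\Psi$ be the character of $\mathrm{Gal}(\Q_\infty/\Q)$ which sends a fixed generator to $1+S$. We form the Selmer complex of $W_x\otimes\Psi$ over the open unit disc with coordinate $S$. Its sheaf $H^2$ is the \emph{cyclotomic Selmer module} of $W_x$, the finite slope analogue of the dual Selmer group (see \cite{Po}). When it is torsion, a generator of its divisor is its characteristic power series.

We have imposed no condition away from $p$. At a classical point, imposing the unramified conditions would change the complex by terms which are acyclic at $S=0$, by purity. This has no effect on Theorem \ref{B}. The Bockstein argument below follows \cite{Be2}.

\begin{proof}[Proof of Theorem \ref{B}]
(1) The forms in question lie in an affinoid subset of the eigencurve, since their weights lie in an affinoid and their slopes are bounded. The preimage of this subset in the normalization is affinoid. It meets finitely many components, and it meets each discrete analytic subset in a finite set. Only finitely many of the forms have weight at most $2h+2$. By Theorem \ref{A}, all but finitely many of them are regular points $x$ as in Remark \ref{compare}, with $\Lc(W_x)\neq0$.

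(2) For such an $x$, the only non-zero cohomology groups are $\tilde H_x^1=\sigma_0$ and $\tilde H_x^2$, both of dimension $e$. Near $S=0$, the Selmer complex of $W_x\otimes\Psi$ is therefore given by a matrix $SB+O(S^2)$ of size $e\times e$, placed in degrees $1$ and $2$. Here $B\colon\tilde H_x^1\to\tilde H_x^2$ is the Bockstein map.

The map from $R\Gamma(\Rc\otimes\sigma_0\otimes\Psi)[-1]$ to the Selmer complex commutes with Bockstein maps. The derivative of $\Psi$ at $S=0$ restricts at $p$ to a non-zero multiple of $\log$. So $B$ is a non-zero multiple of $i_{\log}$, which is invertible because $\Lc(W_x)\neq0$. The stalk of the Selmer module at $S=0$ is thus killed by $S$ and has length $e$. Since the disc is connected, the module is torsion.
\end{proof}

\begin{remark}\label{ordinary}
In this section, the non-ordinarity of $C$ was used only through Theorem \ref{C}. So the $\Lc$-invariants are also generically non-zero, for all $n$ and $\sigma$, on any Hida family which contains a Steinberg point with $\Lc_\FM\neq0$. By \cite{BDGP}, this applies to the family through an elliptic curve with multiplicative reduction at $p$, which is the situation studied in \cite{Gr} and \cite{Hi2}. A general Hida family has no Steinberg point.
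\end{remark}

\begin{thebibliography}{BLGGT}

\bibitem[An]{An} J.~An, \emph{Slope distributions of $\Lc$-invariants for modular forms}, arXiv:2411.03278.

\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BDGP]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain, G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996).

\bibitem[Be1]{Be1} D.~Benois, \emph{A generalization of Greenberg's $\Lc$-invariant}, Amer. J. Math. 133 (2011).

\bibitem[Be2]{Be2} D.~Benois, \emph{On extra zeros of $p$-adic $L$-functions: the crystalline case}, in Iwasawa Theory 2012, Springer, 2014.

\bibitem[BP]{BP} J.~Bergdall, R.~Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).

\bibitem[Col]{Col} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

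\bibitem[CM]{CM} R.~Coleman, B.~Mazur, \emph{The eigencurve}, in Galois Representations in Arithmetic Algebraic Geometry, Cambridge Univ. Press, 1998.

\bibitem[Cz]{Cz} P.~Colmez, \emph{Invariants $\Lc$ et d\'eriv\'ees de valeurs propres de Frobenius}, Ast\'erisque 331 (2010).

\bibitem[Con]{Con} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[Em]{Em} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[Gr]{Gr} R.~Greenberg, \emph{Trivial zeros of $p$-adic $L$-functions}, Contemp. Math. 165 (1994).

\bibitem[GS]{GS} R.~Greenberg, G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem[HJ]{HJ} R.~Harron, A.~Jorza, \emph{On symmetric power $\Lc$-invariants of Iwahori level Hilbert modular forms}, Amer. J. Math. 139 (2017).

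\bibitem[HN]{HN} S.~Hattori, J.~Newton, \emph{Irreducible components of the eigencurve of finite degree are finite over the weight space}, J. reine angew. Math. 763 (2020).

\bibitem[Hi1]{Hi1} H.~Hida, \emph{Greenberg's $\Lc$-invariants of adjoint square Galois representations}, Int. Math. Res. Not. (2004).

\bibitem[Hi2]{Hi2} H.~Hida, \emph{$\Lc$-invariant of the symmetric powers of Tate curves}, Publ. RIMS 45 (2009).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Liu]{Liu} R.~Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).

\bibitem[LTXZ]{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao, B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[LWX]{LWX} R.~Liu, D.~Wan, L.~Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

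\bibitem[Mok]{Mok} C.~P.~Mok, \emph{$\Lc$-invariant of the adjoint Galois representation of modular forms of finite slope}, J. London Math. Soc. 86 (2012).

\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Pa]{Pa} V.~Pa\v{s}k\=unas, \emph{Admissible unitary completions of locally $\Q_p$-rational representations of $\GL_2(F)$}, Represent. Theory 14 (2010).

\bibitem[Po]{Po} J.~Pottharst, \emph{Analytic families of finite-slope Selmer groups}, Algebra Number Theory 7 (2013).

\bibitem[Wa]{Wa} L.~Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\bibitem[Zh]{Zh} X.~Zhang, \emph{Selmer groups of symmetric powers of ordinary modular Galois representations}, arXiv preprint, February 2018.

\end{thebibliography}

\end{document}
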